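\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\def\R{{\mathbb R}}
\def\eps{\varepsilon}
\def\na{\nabla}
\def\pa{\partial}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Collision of porous medium fronts]{Doubly exponential blow-up of the curvature at the collision of two porous medium fronts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the free boundary of the porous medium equation just after two smooth fronts have touched. In every dimension $d\ge2$ and for every $m>1$, we show that at time $t$ after a nondegenerate contact the curvature is at least $\exp\exp((\Theta+o(1))/\sqrt t)$, where $\Theta$ is an explicit constant. When the two fronts are mirror images of each other, we prove that the free boundary is smooth for small $t>0$ and that this rate, including the constant, is exact. The corner created by the collision is therefore rounded at once, but only on a doubly exponentially small scale. Magnifying this corner, we obtain a non-planar traveling wave of the porous medium equation in the plane, whose dry region is convex and has half-width asymptotic to $\pi s/((m-1)\log\log s)$ at distance $s$ from its tip.
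\end{abstract}

\maketitle

\section{Introduction}

\subsection{The porous medium equation and the collision of its fronts}
Let $m>1$, $d\geq 2$, and let $u\ge0$ be a continuous, compactly supported weak solution of
\begin{equation}\label{pme}
\pa_t u=\Delta u^m \qquad\mbox{in }\R^d\times[-1,1].
\end{equation}
Where it is positive, the pressure $p=\frac m{m-1}u^{m-1}$ satisfies
\begin{equation}\label{eq:p}
\pa_t p=(m-1)p\Delta p+|\na p|^2 .
\end{equation}
We call a point {\it wet} if $u>0$ there and {\it dry} otherwise. The free boundary $\Gamma(t)=\pa\{u(\cdot,t)>0\}$ advances with normal speed $|\na p|$ as long as the solution is regular.

The simplest way in which regularity is lost is that two wet regions run into each other. This already happens for the solution issued from two point masses. A neck of width about $\sqrt t$ forms, and along its rim the two fronts meet at an angle of order $\sqrt t$. Without the second order term in \eqref{eq:p}, the rim would remain a corner. Diffusion should round it off, and the question addressed here is {\bf on which scale} it does so. The geometry suggests a power of $t$. We will see that the scale is doubly exponentially small in $1/\sqrt t$.

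\subsection{Known results on the regularity of the free boundary}
Caffarelli and Friedman \cite{CF} showed that solutions and moving free boundaries are H\"older continuous. Further regularity is known in the following situations:
\begin{enumerate}
\item For large times and nondegenerate data, the free boundary is Lipschitz \cite{CVW}, then $C^{1,\alpha}$ \cite{CW}, and in fact smooth \cite{Koch}.
\item A solution which is close enough to a planar wave is smooth, by the theorem of Kienzler, Koch and V\'azquez \cite{KKV}.
\item Monotonicity in a cone of spatial directions implies smoothness outside the initial support. This was conjectured in \cite{KKV} and recently proved by Liu, Wang and Zhou \cite{LWZ}.
\end{enumerate}
These are criteria for smoothness, and they give no rate near a change of topology. The singularity which is well understood is the filling of a round hole, described by the self-similar solutions of Aronson and Graveleau \cite{AG,AA}. The local interaction of two equally pressurized regions was taken up by Lacey and V\'azquez \cite{LV}. Nearly parallel fronts also meet when an elongated hole closes, a problem studied numerically and by formal asymptotics by Angenent, Aronson, Betel\'u and Lowengrub \cite{AABL}. These two papers are the closest to ours, and we claim no priority for the formal picture of the interaction. We are not aware of an earlier proof of a rate for the curvature after a collision, from above or from below.

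\subsection{Main results: General collisions}
We write $z=(x,y)\in\R^{d-1}\times\R$.

\begin{definition}\label{def:col}
The solution $u$ has a nondegenerate collision at $(0,0)$ if, near this point and for $t\le0$,
$$p=\max(p_+,0)+\max(p_-,0),$$
where $p_\pm$ are smooth functions such that:
\begin{itemize}
\item[(i)] $p_\pm(0,0)=0$ and $\na p_\pm(0,0)=\pm c_\pm e_d$ with $c_\pm>0$.
\item[(ii)] Writing $\{p_\pm(\cdot,0)>0\}=\{\pm y>g_\pm(x)\}$, the smallest eigenvalue $\kappa_0$ of $D^2(g_++g_-)(0)$ is positive.
\end{itemize}
\end{definition}

Thus $c_\pm$ are the speeds of the two fronts, and $\kappa_0$ is their least relative curvature. We set
\begin{equation}\label{eq:Theta}
\Theta:=\frac{\pi}{(m-1)\max(c_+,c_-)}\sqrt{\frac{c_++c_-}{2\kappa_0}} .
\end{equation}
Fix a small radius $R>0$. We denote by $\kappa(t)$ the supremum of the absolute values of the principal curvatures of $\Gamma(t)\cap B_R$, with $\kappa(t)=+\infty$ if this set is not a smooth hypersurface.

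\begin{theorem}\label{thm:lower}
If $u$ has a nondegenerate collision at $(0,0)$, then
$$\liminf_{t\to0^+}\ \sqrt t\,\log\log\kappa(t)\ \ge\ \Theta .$$
\end{theorem}

\subsection{Symmetric collisions and traveling waves}

\paragraph{The exact rate.}
The next theorem shows that neither the double exponential nor the constant can be improved.

\begin{theorem}\label{thm:sharp}
Assume in addition that $u$ is even in $y$. Then $\Gamma(t)\cap B_R$ is smooth for all small $t>0$, and
$$\lim_{t\to0^+}\ \sqrt t\,\log\log\kappa(t)=\Theta .$$
\end{theorem}

For example, the solution issued from two equal point masses is the sum of two Barenblatt solutions until they touch, at some time $t_0$. At time $t_0+t$, the maximal curvature near the contact point satisfies
$$\log\log\kappa\ \sim\ \frac{\pi}{m-1}\sqrt{\frac{(d(m-1)+2)\,t_0}{2t}}\qquad\mbox{as }t\to0^+ .$$
We expect the same limit without the symmetry assumption, but in that case we only prove the lower bound. Note also that $\Theta$ tends to $0$ in the incompressible limit $m\to\infty$, for fixed $c_\pm$ and $\kappa_0$. Our estimates are not uniform in $m$.

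\medskip

\paragraph{A non-planar traveling wave.}
In the plane, \eqref{eq:p} has traveling waves $p=P(x+t,y)$ whose dry set is a half-plane. It also has the explicit wave $P=(x+\sqrt{x^2+y^2})/(m+1)$, whose dry set is a half-line (see \cite{B} for solutions of this type). Their pressures grow linearly. The wave which appears at the rim of the neck is of a different kind.

\begin{theorem}\label{thm:TW}
For every $m>1$, the porous medium equation in $\R^2\times\R$ has a solution with pressure $P(x+t,y)$, even in $y$, such that:
\begin{itemize}
\item[(i)] The set $\{P=0\}=\{x\le0,\ |y|\le g(|x|)\}$ is convex and has a smooth boundary.
\item[(ii)] $\displaystyle g(s)\sim\frac{\pi}{m-1}\,\frac{s}{\log\log s}$ as $s\to\infty$.
\item[(iii)] $P(z)\le C|z|/\log\log|z|$ for large $|z|$.
\end{itemize}
Such a wave is obtained as a limit of rescalings of any symmetric nondegenerate collision in the plane.
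\end{theorem}

\paragraph{Origin of the double exponential.}
The following computation is only a guide to the proofs. Choose the unit of time so that the rim moves to the left with speed $1$. The two fronts then have a small speed $1/N$, with $N$ of order $t^{-1/2}$. The dry set is close to the thin wedge $\{x\le-N|y|\}$, and $p\approx|y|/N$ away from the axis. In the moving frame, the slopes of the level sets of $\int u^m\,dt$ approximately solve
$$\frac y\beta\,\Delta f=\pa_xf\quad\mbox{in }\{y>0\},\qquad \beta=\frac N{m-1}.$$
This equation has the solution $e^{-\beta\theta}$, where $\theta$ is the polar angle. The two fronts lie at $\theta=\pm\pi$ and can only influence each other across the half-line $\theta=0$. Their slopes should therefore change by about $e^{-\pi\beta}$ each time the distance to the rim is halved, and about $e^{\pi\beta}$ halvings are needed to open the wedge.

\bigskip

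{\bf Outline for the rest of the paper:}
Section 2 introduces the time integral of $u^m$ and collects the estimates that we use for it. In Section 3 we show that a thin wedge persists over exponentially many scales, which gives Theorem \ref{thm:lower}. In Section 4 we show that it opens at the predicted rate, which gives Theorem \ref{thm:sharp}. The traveling wave is constructed in Section 5.

\section{Preliminaries: The integrated equation}

We use the following facts, which can be found in \cite{V}. Solutions are smooth where they are positive, propagate with finite speed and satisfy the comparison principle. Bounded solutions satisfy interior H\"older estimates. For a solution of \eqref{pme}, the function $t\mapsto(1+t)p(z,t)$ is nondecreasing, so wet points stay wet.

We also need the main theorem of \cite{KKV}. Here and below, $Q_r=B_r\times(-r,0]$.

\begin{theorem}[{\cite[Theorem 1]{KKV}}]\label{thm:KKV}
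There exist $\delta_0,C>0$, depending on $d$ and $m$, with the following property. If $e$ is a unit vector and $p$ is the pressure of a continuous weak solution such that
$$(z\cdot e+t-\delta_0)_+\le p\le(z\cdot e+t+\delta_0)_+\quad\mbox{in }Q_1,$$
then $\Gamma(0)\cap B_{1/2}$ is a smooth hypersurface with curvatures bounded by $C$.
\end{theorem}

Throughout the paper we write
$$k=\frac m{m-1},\qquad v=u^m=(p/k)^k,\qquad a=(m-1)p,\qquad L=a\Delta-\pa_t .$$
In a ball which is dry at some time $t_1$, we define the {\it potential} $w(z,t)=\int_{t_1}^tv(z,s)\,ds$. This is the analogue of the Baiocchi--Duvaut transform for the Stefan problem \cite{D}. It satisfies
\begin{equation}\label{eq:w}
\Delta w=u,\qquad \pa_tw=v,\qquad \{w>0\}=\{u>0\}.
\end{equation}
By elliptic regularity, $\na w$ and $D^2w$ are continuous and $w$ is smooth in the wet set. At dry points $w$ is minimal, so $\na w=0$ and $D^2w\ge0$. In the wet set, for every unit vector $e$,
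\begin{equation}\label{eq:L}
Lv=0,\qquad Lw_e=0,\qquad Lw_{ee}=-m(m-1)u^{m-2}u_e^2\le0 .
\end{equation}
We denote by $T(z)$ the last time at which $z$ is dry.

Three remarks will be used repeatedly. First, a linear inequality between $\na w$ and $v=\pa_tw$ says that $w$ is monotone in a space-time direction, so that wetness propagates in this direction. Second, the scaling $p\mapsto\tau\ell^{-2}p(\ell z,\tau t)$ preserves the equation, multiplies $\na w/v$ by $\ell/\tau$, and leaves $D^2w/u$ unchanged. Third, if the plane $\{y=0\}$ is dry inside a cylinder, then $u\chi_{\{y>0\}}$ is again a solution there, with potential $w\chi_{\{y>0\}}$. We call it the {\it upper phase}.

Our basic tool converts a bound by a constant into a bound by $v$.

\begin{lemma}\label{lem:loc}
Let $h$ be continuous on $\overline{B_r(z_0)}\times[t_1,t_2]$. Assume that $Lh\ge0$ in the wet set, and that $h\le0$ in the dry set and at $t=t_1$. If $h\le M$ with $M\geq 0$, then
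$$h(z_0,t)\le CM\Big(\frac{t-t_1}{r^2}\Big)^kv(z_0,t),\qquad C=C(d,m).$$
In particular, if $h\le\Lambda v$ and $p\le P$, then $h(z_0,t)\le C\Lambda\big((t-t_1)P/r^2\big)^kv(z_0,t)$.
\end{lemma}

\begin{proof}
Take $(z_0,t_1)=(0,0)$ and set $\Psi=|z|^2+Ktp$ with $K=2d(m-1)+4$. By \eqref{eq:p} we have $Lp=-|\na p|^2$, and the Cauchy--Schwarz inequality gives $|\na\Psi|^2\le\Psi\,(4+Kt|\na p|^2/p)$. Since $(k-1)a=p$,
$$L\Psi^k=k\Psi^{k-1}\Big(2da-Kp-Kt|\na p|^2+p\frac{|\na\Psi|^2}{\Psi}\Big)\le0 .$$
The maximum principle in the wet set gives $h\le Mr^{-2k}\Psi^k$, which we evaluate at $z=0$.
\end{proof}

The next lemma recovers the size of the pressure from the ratio $\na w/v$.

\begin{lemma}\label{lem:growth}
\begin{itemize}
\item[(i)] Let $\zeta\ge0$ and $A,N>0$. If, at a fixed time, $w_e+\zeta\ge Nv$ and $w_{ee}\le Au$ on the segment $[z,z+\ell e]$, then
$$p(z+\ell e)\le k\Big(\frac{w_e(z)+\zeta}N\Big)^{1/k}+\frac{A\ell}N .$$
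\item[(ii)] Let $\tau=t-T(z)>0$. Assume that in $\overline{B_{\tau/2\Lambda}(z)}\times[T(z),t]$ we have $|\na w|\le\Lambda v$, and $p(\cdot,s)\le2p(\cdot,s')$ for $s\le s'$. Then $p(z,t)\ge c\,\tau/\Lambda^2$ with $c=c(d,m)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Increasing $\zeta$ slightly, we may assume that $w_e+\zeta>0$. The function $F=k((w_e+\zeta)/N)^{1/k}$ satisfies $F\ge p$ and $F_e=((w_e+\zeta)/N)^{-1/m}w_{ee}/N\le A/N$.

(ii) Suppose that $w(\cdot,t-\tau/2)-\lambda|\cdot-z|^{k+1}$ attains its maximum over the ball, which is positive, at an interior point at distance $r$ from $z$. At this wet point $u\le C\lambda r^{k-1}$, so $r>0$, and $\Lambda u^m\ge|\na w|\ge\lambda r^k$. Since $m(k-1)=k$, this is impossible for $\lambda=c\Lambda^{1-k}$ with $c$ small. The maximum is thus attained on the sphere. Using $|\na w|\le\Lambda v$ again,
$$\lambda\Big(\frac\tau{2\Lambda}\Big)^{k+1}\le\max_{\overline{B_{\tau/2\Lambda}(z)}}w(\cdot,t-\tau/2)\le w(z,t)\le2^k\tau\, v(z,t).\qedhere$$
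\end{proof}

Finally we need a quantitative form of the principle that Lipschitz fronts are regular \cite{CW,Koch}, with hypotheses on $w$ instead of $p$. The proof of (i) and (ii) follows the pattern introduced by Caffarelli for the obstacle problem \cite{C1,C2}.

\begin{lemma}\label{lem:lip}
Let $\Lambda\geq1$ and $|e|=1$. Assume that $0\in\Gamma(0)$ and that, in $Q_1$,
$$|\na w|\le\Lambda v,\qquad w_e\ge v/\Lambda,\qquad D^2w\ge-uI,\qquad p(\cdot,s)\le2p(\cdot,s')\ \mbox{ for }s\le s'.$$
Then the following holds, with positive constants $r_0,s_0,\alpha,C$ depending on $d,m,\Lambda$:
\begin{itemize}
\item[(i)] For every $s\in(0,s_0]$ we have $1/C\le v(r_0e,-s)\le C$, and there is $c_s=c_s(d,m,\Lambda)>0$ with the following property. If $h$ is a linear combination of $v$ and the components of $\na w$, and $h\ge0$ in $Q_1$, then $h\ge c_s\,h(r_0e,-s)\,v$ in $Q_{c_s}$.
\item[(ii)] The oscillation of $\na w/v$ in the wet part of $Q_r$ is at most $Cr^\alpha$.
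\item[(iii)] If $|\na w-ve|\le\eta v$ in $Q_1$, then $|p-(z\cdot e+t)_+|\le\omega(\eta)$ in $Q_{r_0}$, where $\omega$ depends on $d,m,\Lambda$ and $\omega(0^+)=0$.
\item[(iv)] $\Gamma(0)$ is smooth near $0$, with curvatures bounded by $C$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $w$ is nondecreasing in a space-time cone of directions around $(e,0)$. Near the origin, the wet set is therefore the region above a Lipschitz graph in the direction $e$. Let $\varrho$ be the height above this graph. We have $T(z)\ge-\Lambda|z|$ and $t-T(z)\ge\varrho/\Lambda$. For $r_0$ small, Lemma \ref{lem:growth} thus gives
\begin{equation}\label{eq:lin}
c\varrho\le p\le C\varrho\qquad\mbox{in the wet part of }Q_{3r_0}.
\end{equation}

(i) For $s_0$ small, $\varrho(r_0e,-s)\geq r_0/2$, and $\varrho$ increases along the segment joining any point of $Q_{s/2}$ to $(r_0e,-s)$. Let $\sigma>0$. By \eqref{eq:lin}, $L$ is uniformly parabolic in $\{\varrho\ge\sigma/2\}$. The Harnack inequality \cite{KS} along these segments gives $h\ge\lambda v$ in $Q_{s/2}\cap\{\varrho\ge\sigma\}$, with $\lambda=c(\sigma,s)\,h(r_0e,-s)$. Hence $\lambda v-h\le C\lambda\sigma^k$ in $Q_{s/2}$. Let $r=s/(20\Lambda)$. The ball $B_{2r}$ is dry at time $-2\Lambda r$, so Lemma \ref{lem:loc} yields $\lambda v-h\le C(s)\lambda\sigma^kv$ in $Q_r$. We choose $\sigma$ such that $C(s)\sigma^k\le1/2$.

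(ii) Let $l_-$ and $l_+$ be the infimum and the supremum of a component $w_i/v$ in $Q_1$. Applying (i) to $w_i-l_-v$ and to $l_+v-w_i$ reduces the oscillation by a fixed factor in a smaller cylinder. The hypotheses are invariant under $p\mapsto p(rz,rt)/r$, so we can iterate.

(iii) Consider a sequence of solutions with $\eta\to0$. By \eqref{eq:lin} and the H\"older estimates, a subsequence converges uniformly in $Q_{2r_0}$. The limit satisfies $\na w=e\,\pa_tw$, so $w=W(z\cdot e+t)$ with $W''=(W')^{1/m}$. By \eqref{eq:lin} its wet set is $\{z\cdot e+t>0\}$. Integrating, we find $p=(z\cdot e+t)_+$.

(iv) By (ii), there is a vector $\nu$ with $1/\Lambda\le|\nu|\le\Lambda$ and $|\na w-v\nu|\le Cr^\alpha v$ in $Q_r$. After a scaling, (iii) applies with $e=\nu/|\nu|$ and with $\eta$ as small as we wish. Moreover the set $\{z\cdot e+t\le-\eta\}$ is then dry. Theorem \ref{thm:KKV} concludes the proof.
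\end{proof}

\section{General collisions: Proof of Theorem \ref{thm:lower}}

\subsection{Persistence of a thin wedge}
We first describe the configuration seen near the rim, when its speed is normalized to $1$. We write $x=(x_1,x')$, the variable $x'$ being absent if $d=2$. The parameter $\eps>0$ is small, $N$ is large, and we always set
$$\beta=\frac N{m-1}.$$

\begin{definition}\label{def:H}
A solution satisfies $H(\rho,N)$ if, at time $0$, the origin is dry and the points $se_1$ are wet for small $s>0$, and if in $B_{4\rho}\times[-8\rho,0]$:
\begin{itemize}
\item[(a)] $|\na_xw-ve_1|\le\eps v$, \ $D^2w\ge-\rho^{-1}vI$, \ and $p(\cdot,s)\le(1+\eps)p(\cdot,s')$ for $s\le s'$.
\item[(b)] $|w_y|\le N^2v$ and $p\le\rho N^{-1}\log N$.
\item[(c)] $\sgn(y)\,w_y\ge(1-\eps)Nv$ for $t\le-5\rho$.
\end{itemize}
\end{definition}

Conditions (a) and (b) imply that
\begin{equation}\label{eq:dry}
\mbox{the points with }\ t+x_1+\eps|x|+N^2|y|\le0\ \mbox{ are dry,}
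\end{equation}
and that $w_{yy}\le(1+\eps)u$ and $D^2w\ge-uI$ for $N$ large. By (a), for $|x'|\le\rho$ and $-\rho\le t\le0$ the dry part of the plane $\{y=0\}$ has the form $\{x_1\le X(x',t)\}$. Here $X(0,0)=0$, and $X(x',t)+t$ is $2\eps$-Lipschitz in each of $x'$ and $t$. We set
$$\xi_0=x_1-X(x',t).$$

\begin{proposition}\label{prop:persist}
Let $0<\gamma<\pi$, $\eps\le\eps_0(\gamma)$ and $N\ge N_0(\gamma,\eps)$. Assume $H(\rho,N)$ and set $r_1=\rho\exp(-e^{\gamma\beta})$. Then, in $B_{\rho/8}\times[-\rho/8,0]$:
\begin{itemize}
\item[(i)] $Np\le2(|\xi_0|+|y|+r_1)$.
\item[(ii)] $\sgn(y)\,w_y\ge(1-4\eps)Nv$ wherever $\xi_0\le2|y|$ and $|\xi_0|+|y|\ge2r_1$.
\end{itemize}
\end{proposition}

\begin{proof}
We take $\rho=1$. Given a point $(x,y,t)$ of the cylinder, we move the origin to $(X(x',t),x',0,t)$. Then (a), (b), (c) and \eqref{eq:dry} hold in $B_3\times[-7,0]$, and we have to prove (i) and (ii) at time $0$, at a point $z=(\xi_0,0,y)$ with $|z|\le1/2$. We work in $Q=\overline{B_1}\times[-5,0]$. Constants $C$ depend only on $d$ and $m$, while $c_\eps,C_\eps$ may also depend on $\eps$.

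Let
$$\sigma=\sqrt{|z|^2+t^2+r_1^2},\qquad \xi=x_1+t+2\eps\sigma,\qquad (\xi,y)=(r\cos\theta,r\sin\theta),\quad|\theta|\le\pi .$$
By \eqref{eq:dry}, wet points satisfy $\xi+N^2|y|\ge\eps\sigma$. Hence the set $\{\xi\le0,\ y=0\}$ is dry, and
\begin{equation}\label{eq:rmin}
r\ge\eps r_1/(2N^2)\qquad\mbox{in the wet set.}
\end{equation}
We have $|\na\xi-e_1|\le2\eps$, $|\pa_t\xi-1|\le2\eps$ and $|D^2\xi|\le C/r$. Consequently
\begin{equation}\label{eq:polar}
\pa_tr=\pa_t\xi\cos\theta,\qquad\pa_t\theta=-\pa_t\xi\,\frac{\sin\theta}r,\qquad|\Delta\log r|+|\Delta\theta|\le\frac C{r^2}.
\end{equation}
Moreover, for a function of $(\xi,y)$, the length of the gradient in $z$ is between $1-2\eps$ and $1+2\eps$ times that of the gradient in $(\xi,y)$. We set
$$\delta=\sqrt\eps,\qquad\theta_0=4\eps,\qquad\theta_1=\pi-\delta .$$

\medskip
\noindent{\bf Step 1: The boundary of $Q$.}
At $t=-5$, condition (c) and Lemma \ref{lem:growth}(i) give $Np\le(1+3\eps)|y|$ in $B_2$, and we have $\xi<0$. We claim that on the parabolic boundary of $Q$,
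\begin{equation}\label{eq:bdry}
\sgn(y)\,w_y\ge(1-2\eps)Nv\ \mbox{ if }|\theta|\ge\theta_0,\qquad\quad Np\le C\eps\xi\ \mbox{ if }|\theta|\le2\theta_0 .
\end{equation}
Consider first any $(z,t)\in Q$, say with $y>0$, such that the ball $B_{\eps^2}(z)$ meets the plane $\{y=0\}$ only at points which are dry at time $t$. We apply Lemma \ref{lem:loc} in this ball to $((1-\eps)Nv-w_y)\chi_{\{y>0\}}$. The error is at most $C_\eps N^2(N^{-1}\log N)^kv\le\eps Nv$, since $k>1$. This gives the first inequality of \eqref{eq:bdry} at $(z,t)$.

Now let $|z|=1$. If $\xi\le\eps/2$, then $t+x_1+\eps|x|\le-\eps/2$. The previous argument applies on the whole segment from $(x,0)$ to $z$, so Lemma \ref{lem:growth}(i) gives $Np\le2|y|$, and \eqref{eq:bdry} follows. Assume that $\xi>\eps/2$. If $|\theta|\ge\theta_0$, then $|y|\ge2\eps^2$ and the ball does not meet the plane. If $|\theta|\le2\theta_0$, we apply Lemma \ref{lem:loc} to $v-\sup_{B_{\eps^2}(z)}v(\cdot,-5)$ and find $Np\le C(|y|+\eps^2)\le C\eps\xi$. This proves \eqref{eq:bdry}.

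\medskip
\noindent{\bf Step 2: The barrier.}
In this step and the next one we assume that, for some $t^*\in[-5,0]$,
\begin{equation}\label{eq:boot}
Np\le|y|+\delta r\qquad\mbox{in }Q^*:=Q\cap\{t\le t^*\}.
\end{equation}
Define
$$\lambda(\theta)=\frac{(1-\delta)\sin\theta}{\sin\theta+\delta},\qquad\phi(\theta)=\int_{\theta_0}^\theta\lambda,\qquad\mu=N^2e^{-\beta\phi(\theta_1)} .$$
Since $\phi(\theta_1)\to\pi$ as $\eps\to0$, we may assume that $\phi(\theta_1)>\gamma$. Consider the nonnegative functions
$$Z_1=Nr^ke^{-\beta\phi(\theta)}(\theta_1-\theta)_+^{k+1},\qquad Z_2=v\log\frac1{vr}.$$
We claim that $L(Z_1+\mu Z_2)\le0$ in the wet part of $Q^*\cap\{\theta>\theta_0\}$. Note that $Z_1$ is $C^2$ there, and that \eqref{eq:boot} reads $a\le r(\sin\theta+\delta)/\beta$.

Using $Lv=0$, Young's inequality and \eqref{eq:polar}, we get
$$LZ_2=-a\frac{|\na v|^2}v-2a\na v\cdot\na\log r-vL\log r\le\frac vr\Big(\pa_t\xi\cos\theta+\frac C\beta\Big).$$
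Thus $LZ_2\le2v/r$ everywhere, and $LZ_2\le-v/(2r)$ for $\theta\ge3\pi/4$.

For $\theta_0<\theta<\theta_1$, put $s=\theta_1-\theta$ and $q=-\pa_\theta\log Z_1=\beta\lambda+(k+1)/s$. In this range $\sin\theta\ge c_\eps$, $q\ge c_\eps\beta$ and $\pa_\theta q\ge-C_\eps\beta$. Therefore
$$|\na\log Z_1|^2\le(1+2\eps)^2\frac{q^2+k^2}{r^2},\qquad\Delta\log Z_1\le\frac{C_\eps q}{r^2},\qquad\pa_t\log Z_1=\pa_t\xi\,\frac{k\cos\theta+q\sin\theta}r .$$
The function $\lambda$ was chosen so that $a\beta\lambda\le(1-\delta)r\sin\theta$. Since $(1+2\eps)^2(1-\delta)\le1-2\eps-\delta/2$, we obtain for $N$ large
\begin{equation}\label{eq:LZ}
\frac{r^2LZ_1}{qZ_1}\le a\big((1+2\eps)^2q+C_\eps\big)-(1-2\eps)r\sin\theta+\frac{2kr}q\le-c_\eps r+\frac{2(k+1)a}s .
\end{equation}
For $\theta\le3\pi/4$ this gives $LZ_1\le-c_\eps r^{k-1}e^{-\beta\phi(3\pi/4)}$, which dominates $\mu LZ_2\le2\mu r^{k-1}$. For $\theta\ge3\pi/4$, \eqref{eq:LZ} shows that $LZ_1$ can be positive only where $0<s\le C_\eps a/r\le C_\eps/\beta$. At such points $q\le C_\eps/s$, so
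$$LZ_1\le C_\eps Ne^{-\beta\phi(\theta_1)}r^{k-2}s^{k-1}a\le C_\eps Ne^{-\beta\phi(\theta_1)}\frac{a^k}r\le\frac{\mu v}{2r},$$
because $a^k$ is a constant multiple of $v$. The claim follows.

The function $G=(1-2\eps)Nv-w_y$ solves $LG=0$ and vanishes in the dry set. It is nonpositive on the relevant part of the parabolic boundary of $Q$, by \eqref{eq:bdry}. On $\{\theta=\theta_0\}$, (b) and \eqref{eq:boot} give $G\le2N^2v\le2Nr^k\le Z_1$. The maximum principle yields $G\le Z_1+\mu Z_2$.

We have $Z_2\le\Lambda v+e^{-\Lambda}/r$ for every $\Lambda>0$, and we take $\Lambda=\eps N/\mu$. Since $\phi(\theta_1)>\gamma$, the ratio of $\Lambda$ to $\log(1/r_1)=e^{\gamma\beta}$ tends to infinity with $N$. By \eqref{eq:rmin}, $\mu e^{-\Lambda}/r\le e^{-N}r^k$ in the wet set. Also, $Z_1\le e^{-c_\eps N}r^k$ for $\theta\ge2\theta_0$. The same argument applies in $\{y<0\}$, and we arrive at
\begin{equation}\label{eq:almost}
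\sgn(y)\,w_y\ge(1-3\eps)Nv-e^{-c_\eps N}r^k\qquad\mbox{in }Q^*\cap\{|\theta|\ge2\theta_0\}.
\end{equation}

\medskip
\noindent{\bf Step 3: Improvement of \eqref{eq:boot}.}
Let $\Sigma=Q^*\cap\{|\theta|\le2\theta_0\}$, and let $A<\infty$ be the supremum of $Np/\xi$ over the wet points of $\Sigma$ (with $A=0$ if there are none). Take a point of $Q^*$ with $\theta\ge2\theta_0$, and let $r$ denote its radius. On the segment from $(x,-y)$ to $(x,y)$ the radius is at most $2r$. The segment meets $\Sigma$ in an interval $[-y_1,y_1]$ with $y_1\le C\eps r$, or not at all. In the latter case $(x,0)$ is dry, and we set $y_1=0$. With $\zeta=e^{-c_\eps N}(2r)^k$, \eqref{eq:almost} gives $w_y(x,-y_1)\le\zeta$. Since $w_{yy}\le2u$,
$$w_y(x,y_1)\le\zeta+C\eps r\,(Ar/N)^{k-1}.$$
We apply Lemma \ref{lem:growth}(i) on $[y_1,y]$, and argue in the same way for $y<0$. This gives
\begin{equation}\label{eq:out}
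Np\le|y|+C\big(\eps+\eps^{1/k}A^{1-1/k}\big)r\qquad\mbox{in }Q^*\cap\{|\theta|\ge2\theta_0\}.
\end{equation}
In $\Sigma$ we have $a\le C\xi/N$, so that $L\xi^k\le0$. We compare $v$ with a multiple of $\xi^k$ in $\Sigma$, using \eqref{eq:bdry} and \eqref{eq:out} on its boundary. We find $A\le C(\eps+\eps^{1/k}A^{1-1/k})$, that is, $A\le C\eps$. Hence
$$Np\le|y|+C\eps r\qquad\mbox{in }Q^*.$$
We may assume that $C\eps<\delta$. Now \eqref{eq:boot} holds for $t^*=-5$, and $r$ is bounded below in the wet set. By continuity, \eqref{eq:boot} and \eqref{eq:almost} hold with $t^*=0$. In particular (i) is proved.

\medskip
\noindent{\bf Step 4: Proof of (ii).}
Let $z=(\xi_0,0,y)$ be as in (ii), say with $y>0$, and let $D=|z|\ge r_1$. Either $y\ge D/3$ or $\xi_0\le-D/2$. Consider the cylinder $B_{D/20}(z)\times[t_1,0]$ with $t_1=\max(-5,-3N^2D)$. In the first case we have $y\ge D/4$ and $\xi\le2D$ in this cylinder, and in the second case $\xi<0$. In both cases $|\theta|\ge2\theta_0$ and $r\le CN^2D$ in the cylinder, and it meets $\{y=0\}$ only at dry points.

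The function $h=((1-3\eps)Nv-w_y)\chi_{\{y>0\}}$ is nonpositive at $t_1$, by (c) or by \eqref{eq:dry}. It is at most $e^{-c_\eps N}(CN^2D)^k$, by \eqref{eq:almost}. Lemma \ref{lem:loc} gives $h\le CN^{4k}e^{-c_\eps N}v\le\eps Nv$ at $(z,0)$.
\end{proof}

\subsection{The solution near the collision}\label{sec:col}
Let $u$ have a nondegenerate collision at $(0,0)$. Constants may now depend on $u$. By \eqref{eq:p}, $\pa_tp_\pm(0,0)=c_\pm^2$. A ball around the origin is therefore dry at some negative time, and $w$ is defined in it. Lemma \ref{lem:loc} applied to $\pm w_e$ and to $-w_{ee}$ gives
\begin{equation}\label{eq:apriori}
|\na w|\le Cv,\qquad D^2w\ge-CvI\qquad\mbox{near }(0,0).
\end{equation}
In particular $T$ is Lipschitz.

If $\bar z$ is near $0$ and dry at time $0$, then $p(z,0)\le C|z-\bar z|\le C(\ell^2+|z-\bar z|^2)/\ell$ for all $z$ and all $\ell>0$. The function $A(t)(\ell^2+|z-\bar z|^2)$ is a supersolution of \eqref{eq:p} when $A'=(2d(m-1)+4)A^2$. Together with the monotonicity of $(1+t)p$, this gives, for small $\ell$,
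\begin{equation}\label{eq:pbound}
p\le C\ell\qquad\mbox{in }B_{\ell}(\bar z)\times[-c\ell,c\ell].
\end{equation}

If the two fronts moved vertically with speeds $c_\pm$, they would meet above $x$ at the time $S(x)$ and at the height $Y(x)$ given by
$$S=\frac{g_++g_-}{c_++c_-},\qquad Y=g_+-c_+S=-g_-+c_-S .$$

\begin{lemma}\label{lem:tang}
Let $A\ge1$ and $\eta\in(0,1)$, and let $t>0$ be small depending on $A$ and $\eta$. Let $|\bar x|\le A\sqrt t$ and $\bar z=(\bar x,Y(\bar x))$. For a unit vector $e\in\R^{d-1}$, set $\tau=(e,\pa_eY(\bar x))$. Then
\begin{equation}\label{eq:tang}
|\tau\cdot\na w+\pa_eS(\bar x)\,v|\le C\eta\sqrt t\,v\qquad\mbox{in }B_{\eta\sqrt t}(\bar z)\times[-At,At],
\end{equation}
where $C$ does not depend on $A$ or $\eta$. Moreover, as $(x,y)\to0$,
\begin{equation}\label{eq:T}
T(x,Y(x)+y)=S(x)-\max\Big(\frac y{c_+},-\frac y{c_-}\Big)+o(|x|^2+|y|).
\end{equation}
\end{lemma}

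\begin{proof}
Let $T_\pm$ be the smooth functions defined by $p_\pm(z,T_\pm(z))=0$. In each of the two wet regions, at times $s\le0$, we have $\na w=\int_{T_\pm}^su\na p_\pm$ and $v=\int_{T_\pm}^su\,\pa_tp_\pm$. Hence
\begin{equation}\label{eq:before}
\frac{\na w}v=-\na T_\pm+O(|T_\pm|)=\frac{1+O(|z|)}{c_\pm}\,\big(-\na g_\pm(x),\pm1\big)+O(|x|^2+|y|).
\end{equation}
By the definition of $S$ and $Y$, this gives \eqref{eq:tang} in $B_{2\eta\sqrt t}(\bar z)$ for $s\le0$. For $0\le s\le At$ we use Lemma \ref{lem:loc} with \eqref{eq:apriori} and \eqref{eq:pbound}. The additional error is $O(t^{k/2})v=o(\sqrt t)v$.

Formula \eqref{eq:T} holds for $x=0$, where $T\leq0$ coincides with $T_+$ or $T_-$. To obtain the general case, take $t=|x|^2+|y|$ and integrate \eqref{eq:tang} along the curve $s\mapsto(sx,Y(sx)+y)$, $0\le s\le1$. The error is $O(\eta t)$, and $\eta$ is arbitrary.
\end{proof}

Assume now that $t/2\le S(\bar x)\le2t$. The expected speed of the rim near $\bar z$ is
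$$V=|\na S(\bar x)|^{-1},$$
which is of order $t^{-1/2}$. We use {\it adapted coordinates}: we rotate so that the tangent plane to the graph of $Y$ at $\bar z$ is horizontal, and so that $e_1$ is the tangent direction lying above $-\na S(\bar x)$. The vertical direction changes by an angle $O(\sqrt t)$. Given $\eps$, \eqref{eq:tang} with $\eta$ small and $A$ large shows that in these coordinates
\begin{equation}\label{eq:adapted}
|V\na_xw-ve_1|\le\eps v\qquad\mbox{in }B_{\eta\sqrt t}(\bar z)\times[-At,At].
\end{equation}

\begin{lemma}\label{lem:H}
For every small $\eps$ there is $c>0$ such that the following holds for small $t$. Let $\rho=c\sqrt t$, and let $z_0\in B_\rho(\bar z)$ satisfy $T(z_0)=t$. Then, in adapted coordinates, the solution with pressure $V^{-1}p(z_0+z,t+s/V)$ satisfies $H(\rho,N)$ with
$$N=\frac{(1+\eps/2)\,V}{\max(c_+,c_-)}.$$
\end{lemma}

\begin{proof}
We take $c\le\eta/6$ so small that $8\rho/V\le t$ and $CV\rho\le1$, with $C$ from \eqref{eq:apriori}. The scaling multiplies $\na w/v$ and $D^2w/v$ by $V$. The condition at the origin, (a) and (b) then follow from \eqref{eq:adapted}, \eqref{eq:apriori}, \eqref{eq:pbound} and the monotonicity of $(1+t)p$.

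By \eqref{eq:adapted}, the horizontal plane through $z_0$ is dry in $B_{9\rho/2}(z_0)$ up to the original time $t-5\rho/V$. In particular it separates the two wet regions at time $0$, and \eqref{eq:before} gives $\pm w_y=(1/c_\pm+o(1))v$ on its two sides at that time. We apply Lemma \ref{lem:loc} on each side, in balls of radius $\rho/2$. The error is $O(t^{k/2})v$, and (c) follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lower}}
Fix $\gamma<\pi$ and $\eps\le\eps_0(\gamma)$. As $x\to0$ we have
\begin{equation}\label{eq:gradS}
|\na S(x)|^2\ge\Big(\frac{2\kappa_0}{c_++c_-}+o(1)\Big)S(x),
\end{equation}
with equality along an eigenvector associated with $\kappa_0$. We take $\bar x$ in this direction with $S(\bar x)=t$. The number $N$ of Lemma \ref{lem:H} then satisfies $\pi\beta\ge(\Theta+o(1))/\sqrt t$.

In adapted coordinates, let $\hat T(s)$ be the maximum of $T$ on the vertical segment of length $\rho$ centered at $\bar z+se_1$. The points of this segment where $T\ge0$ lie within $O(t)$ of its center, so \eqref{eq:T} gives $\hat T(0)=t+o(t)$. By \eqref{eq:adapted}, $\hat T$ decreases at a rate comparable to $\sqrt t$. Hence $\hat T(s)=t$ for some $s=o(\sqrt t)$, and we let $z_0$ be a point where this maximum is attained.

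We rescale around $(z_0,t)$ as in Lemma \ref{lem:H}, which does not change lengths, and apply Proposition \ref{prop:persist}. By the choice of $z_0$ and \eqref{eq:adapted}, at the new time $0$,
\begin{equation}\label{eq:ridge}
\mbox{the points of $B_{\rho/8}$ with $x_1>\eps|x|$ are wet.}
\end{equation}

Suppose that $\kappa(t)\le1/(8r_1)$. The free boundary is then smooth. By \eqref{eq:dry} and \eqref{eq:ridge}, it passes through the origin and has a dry side and a wet side there. The vertical axis contains no interior point of the dry set, by \eqref{eq:ridge}, so it is tangent to the free boundary. We follow the geodesic starting in the direction $e_d$ for a length $4r_1$. It ends at a free boundary point $(x,y)$ within distance $r_1$ of $4r_1e_d$, so that $|x|\le r_1$ and $y\ge3r_1$.

The point $(x+2r_1e_1,2r_1)$ is wet by \eqref{eq:ridge}. The segment from this point to $(x,y)$ lies in the region of Proposition \ref{prop:persist}(ii). Along it, the derivative of $w$ is at least $((1-4\eps)N-2(1+\eps))r_1v\ge0$. So $(x,y)$ is wet, which is absurd.

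We conclude that $\kappa(t)\ge1/(8r_1)\ge\exp(e^{\gamma\beta})$, and we let $\gamma\to\pi$. \qed

\section{The symmetric case: Opening of the wedge}

\subsection{Decay of the slope}
We say that a solution satisfies $H^s(\rho,N)$ if it satisfies $H(\rho,N)$, is even in $y$, and
$$0\le\sgn(y)\,w_y\le Nv\qquad\mbox{in }B_{4\rho}\times[-8\rho,0].$$
We record two consequences of Proposition \ref{prop:persist} under this assumption. We use it with $\gamma=1$, so that $r_1=\rho\exp(-e^\beta)$.

First, the dry set is thin:
\begin{equation}\label{eq:thin}
\xi_0\le0\quad\mbox{and}\quad|y|\le3r_1+(1+6\eps)\frac{|\xi_0|}N\qquad\mbox{at the dry points of }B_{\rho/10}\times[-\tfrac\rho{100},0].
\end{equation}
Indeed, points with $\xi_0>0$ are wet, since $w$ increases with $|y|$. If $\xi_0\le0$ and $y$ exceeds the bound in \eqref{eq:thin}, we join the point to the wet point with the same $(x',t)$ and $\xi_0=y=2r_1$. By (a) and Proposition \ref{prop:persist}(ii), $w$ does not decrease along this segment as we move away from the wet point.

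Second, the fronts are flat away from the rim. Let $\bar z\in\Gamma(\bar t)$ with $\bar y>0$ and $\xi_0\le-4b$, where $b\ge r_1$, and assume that $B_b(\bar z)\times(\bar t-Nb,\bar t]$ lies in $B_{\rho/8}\times[-\rho/8,0]$. In this cylinder $\xi_0\le-2b$, so the upper phase is a solution. After the scaling
\begin{equation}\label{eq:front}
\hat p(z,t)=\frac Nb\,p(\bar z+bz,\bar t+Nbt),
\end{equation}
it satisfies $|\na\hat w-\hat ve_d|\le5\eps\hat v$ in $Q_1$. Lemma \ref{lem:lip} thus applies to it, with $e=e_d$ and $\Lambda=2$.

\begin{proposition}\label{prop:step}
Let $\gamma>\pi$, $\eps\le\eps_1(\gamma)$ and $N\ge N_*(\gamma,\eps)$. Then $H^s(\rho,N)$ implies $H^s(\rho',N')$, where
$$\rho'=\rho e^{-N^2}\qquad\mbox{and}\qquad N/2\le N'\le N-e^{-\gamma\beta}.$$
Moreover, the new condition (c) holds with $\eps$ replaced by a quantity which tends to $0$ as $N\to\infty$, uniformly with respect to the solution.
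\end{proposition}

\begin{proof}
We take $\rho=1$ and note that $r_1\ll(\rho')^2$. We denote by $\omega_1,\omega_2$ quantities which depend only on $d,m,\eps$ and tend to $0$ with $\eps$.

\medskip
\noindent{\bf Step 1: A sharp lower bound for the pressure.} We claim that
\begin{equation}\label{eq:low}
Np\ge(1-\omega_1)y\qquad\mbox{if }|z|,|t|\le N^{-3},\quad y\ge(\rho')^2,\quad\xi_0\ge-\eps Ny .
\end{equation}
Choose $\bar t\le t$ such that $\xi_0(x,\bar t)=-\eps Ny$, and let $\bar z=(x,\bar y)$ be the upper free boundary point above $x$ at that time. By \eqref{eq:thin}, $\bar y\le2\eps y$. We use \eqref{eq:front} with $b=y/r_0$. Lemma \ref{lem:lip}(iii) gives $Np(x,y,\bar t)\ge y-\bar y-b\,\omega(5\eps)$, and the last inequality of (a) yields \eqref{eq:low}.

\medskip
\noindent{\bf Step 2: A subsolution.} We now use polar coordinates centered on the wet side of the rim:
$$\sigma=\sqrt{|z|^2+t^2+(\rho')^2},\qquad\xi=x_1+t-8\eps\sigma,\qquad(\xi,y)=(r\cos\theta,r\sin\theta).$$
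The formulas \eqref{eq:polar} remain valid, and $\xi_0\ge\xi+5\eps\sigma$. Let $\theta_2=\pi-\arctan\frac1{\eps N}$ and
$$\mathcal D=\{0\le\theta\le\theta_2,\ \sigma\le N^{-3},\ t\le0\}.$$
In $\mathcal D$ we have $\xi_0\ge5\eps\sigma-\eps Ny$. Where $y\ge\sigma/N$, \eqref{eq:low} gives $p\ge\sigma/(2N^2)$. Where $y\le\sigma/N$, we have $\xi_0\geq4\eps\sigma$ and so $t-T(z)\ge2\eps\sigma$. There Lemma \ref{lem:growth}(ii) gives $p\ge c\eps\sigma/N^2$. It follows that
\begin{equation}\label{eq:D}
v\ge(\sigma N^{-4})^k\qquad\mbox{and}\qquad a\ge(1-\omega_1)\frac y\beta\qquad\mbox{in }\mathcal D .
\end{equation}
Indeed, the second inequality is \eqref{eq:low} if $y\ge(\rho')^2$, and it follows from the first one otherwise.

Let $\zeta=(\rho'N^{-4})^k$, $\beta'=(1+\omega_2)\beta$ and $Z=\zeta\,(e^{-\beta'\theta}-e^{-\beta'\theta_2})$. By \eqref{eq:polar},
$$LZ\ge\frac{\zeta\beta'e^{-\beta'\theta}}{r^2}\Big(a\big((1-8\eps)^2\beta'-C\big)-(1+8\eps)y\Big).$$
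By \eqref{eq:D}, this is nonnegative for a suitable $\omega_2$ and $N$ large. We take $\eps$ so small that $\pi(1+\omega_2)<\gamma$.

We compare $Z$ with the nonnegative solution $G=Nv-w_y$. On $\{y=0\}$, symmetry gives $G=Nv\ge2\zeta$. As $Z\le\zeta$, we have $G\ge Z$ near this part of the boundary, including near the set $\{r=0\}$ where $Z$ is singular. On $\{\theta=\theta_2\}$ we have $Z=0$. On $\{\sigma=N^{-3}\}$, \eqref{eq:D} gives $Z\le e^{-N^2/2}v$. The maximum principle yields
\begin{equation}\label{eq:G}
Nv-w_y+e^{-N^2/2}v\ge Z\qquad\mbox{in }\mathcal D .
\end{equation}

\medskip
\noindent{\bf Step 3: The gain near the front.}
Let $b=\sqrt N\rho'$ and $\bar t=-8b$, and let $\bar z=(0,\bar y)$ be the upper free boundary point at time $\bar t$. By \eqref{eq:thin}, $\bar y\le\rho'$. We use \eqref{eq:front} and Lemma \ref{lem:lip}(i) with $s=\min(s_0,\eps r_0/4)$ and $h=\hat v-\hat w_y$.

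The point $(r_0e_d,-s)$ corresponds to $(0,\bar y+r_0b,\bar t-sNb)$. There $y\ge r_0b$ and $\xi\ge-2sNb\ge-\eps Ny/2$. This point thus belongs to $\mathcal D$, with $\theta\le\theta_2-1/N$ and hence $Z\ge c\,\zeta e^{-\pi\beta'}$. Since $h=N^{k-1}b^{-k}G$, \eqref{eq:G} gives
$$h(r_0e_d,-s)\ge N^{-C}e^{-\pi\beta'}-Ce^{-N^2/2}.$$

Let $N_1$ be the supremum of $w_y/v$ over the wet part of $B_{5\rho'}\cap\{y>0\}$ at time $\bar t$. In the rescaled variables this set lies in $B_{6/\sqrt N}$. Parts (i) and (ii) of Lemma \ref{lem:lip} therefore give, for $N$ large,
$$(1-4\eps)N\le N_1\le N-2e^{-\gamma\beta}$$
and
\begin{equation}\label{eq:pinch}
(N_1-CN^{1-\alpha/2})\,v\le\sgn(y)\,w_y\le N_1v\qquad\mbox{in }B_{5\rho'}\times\{\bar t\}.
\end{equation}

\medskip
\noindent{\bf Step 4: Conclusion.}
By Proposition \ref{prop:persist}(i) at time $0$ and by (a), we have $p\le C\rho'/N$ in $B_{5\rho'}\times[\bar t,0]$. We use Lemma \ref{lem:loc} from time $\bar t$, in balls of radius $\rho'/2$. The factor in its conclusion is then at most $\vartheta=CN^{-k/2}$. Applied to $\pm w_y-N_1v\le(N-N_1)v$, it gives
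$$|w_y|\le N'v\quad\mbox{in }B_{4\rho'}\times[\bar t,0],\qquad N':=N_1+\vartheta(N-N_1)\le N-e^{-\gamma\beta}.$$
The plane $\{y=0\}$ is dry in $B_{9\rho'/2}$ for $t\le-5\rho'$. Applying the lemma in the upper phase to the first inequality of \eqref{eq:pinch}, we get
$$\sgn(y)\,w_y\ge(N_1-CN^{1-\alpha/2}-\vartheta N)\,v\qquad\mbox{in }B_{4\rho'}\times[\bar t,-5\rho'].$$
This is (c), with an error which tends to $0$. Condition (b) follows from the bounds above, and the remaining conditions are inherited from $H^s(\rho,N)$.
\end{proof}

We now iterate this proposition until the slope falls below $N_*$. We write $E=\{y=0,\ x_1=X(x',0)\}$ for the rim at time $0$.

\begin{corollary}\label{cor:iter}
Under the assumptions of Proposition \ref{prop:step}, there is a finite sequence $(\rho_j,N_j)_{0\le j\le J}$, starting from $(\rho,N)$, in which each term is obtained from the previous one by that proposition, and such that
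$$N_J<N_*\qquad\mbox{and}\qquad\log(\rho/\rho_J)\le N^3e^{\gamma\beta}.$$
Moreover, if $z\in\Gamma(0)$ and $|z|=\dist(z,E)\le\rho/16$, then $\Gamma(0)$ is smooth near $z$, with curvatures at most $C/\rho_J$, where $C=C(d,m,N_*)$.
\end{corollary}

\begin{proof}
Each step decreases $N_j$ by at least $e^{-\gamma\beta}$ and $\log\rho_j$ by at most $N^2$. This proves the first assertion.

If $|z|\le\rho_J$, we apply Lemma \ref{lem:lip}(iv) around $z$ at scale $\rho_J$, with $e=e_1$ and $\Lambda=2N_*$. Otherwise, let $j<J$ be the last index such that $|z|\le\rho_j/16$. Then $|z|\geq\rho_{j+1}/16$, which is much larger than the radius $r_1$ associated with $(\rho_j,N_j)$. Since $|z|=\dist(z,E)\le|\xi_0|+|y|$, \eqref{eq:thin} gives $\xi_0\le-|z|/2$ at $z$. Points with $y=0$ and $\xi_0<0$ are interior to the dry set, so we may assume that $y>0$. We use \eqref{eq:front} around $z$ with $b=\frac18\min(|z|,\rho_j/N_j)\ge\rho_J/8$, and apply Lemma \ref{lem:lip}(iv).
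\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}
Here $c_+=c_-$ and $Y=0$. By \eqref{eq:before}, for $R$ small we have $w_y\ge v/(2c_+)$ in $B_{4R}\cap\{y>0\}$ at time $0$.

We first check that $w_y\ge0$ in $B_{3R}\cap\{y>0\}$ for small positive times. This function vanishes on $\{y=0\}$. On the sphere $\{|z|=3R\}$, the points close to that plane remain dry for a short time. At the other points of the sphere, Lemma \ref{lem:loc} gives $w_y\ge(1/(2c_+)-Ct^k)v$. The maximum principle gives the claim.

Let $E(t)$ be the set of points $z_0=(x_0,0)\in B_{3R}$ with $T(z_0)=t$. By \eqref{eq:T}, it is nonempty and $S(x_0)=t+o(t)$ on it. Fix $\gamma>\pi$ and $\eps\le\eps_1(\gamma)$. For $z_0\in E(t)$ we apply Lemma \ref{lem:H} with $\bar z=z_0$. By \eqref{eq:before} and Lemma \ref{lem:loc}, we also have $|w_y|\le(1/c_++o(1))v$ in $B_{4\rho}(z_0)\times[0,t]$. The rescaled solution thus satisfies $H^s(\rho,N)$. By \eqref{eq:gradS}, uniformly in $z_0$,
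$$\pi\beta\le\frac{(1+\eps/2)\,\Theta+o(1)}{\sqrt t}.$$

Let $z\in\Gamma(t)\cap B_R$, and let $z_0$ be a nearest point of $E(t)$. If $|z-z_0|\le\rho/16$, Corollary \ref{cor:iter} shows that $\Gamma(t)$ is smooth near $z$, with curvatures at most
\begin{equation}\label{eq:upper}
Ct^{-1/2}\exp\big(N^3e^{\gamma\beta}\big).
\end{equation}
Assume now that $|z-z_0|>\rho/16$. Then $y\neq0$, since $T(z)=t$ and $z\notin E(t)$, and we take $y>0$. The point $(x,0)$ is dry at time $t$, and $B_{\rho/16}(z)$ does not meet $E(t)$. The plane $\{y=0\}$ is therefore dry in this ball. Lemma \ref{lem:loc} and \eqref{eq:pbound} give $w_y\ge v/(4c_+)$ for the upper phase in $B_{\rho/32}(z)\times[0,t]$. In view of \eqref{eq:apriori}, Lemma \ref{lem:lip}(iv) applies at scale $t$. So $\Gamma(t)$ is smooth near $z$, with curvatures at most $C/t$.

Hence $\Gamma(t)\cap B_R$ is smooth, and \eqref{eq:upper} gives
$$\limsup_{t\to0^+}\sqrt t\,\log\log\kappa(t)\le\frac\gamma\pi\Big(1+\frac\eps2\Big)\Theta .$$
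We let $\eps\to0$ and $\gamma\to\pi$, and use Theorem \ref{thm:lower}. \qed

\section{Traveling wave solutions}

\begin{proof}[Proof of Theorem \ref{thm:TW} (Existence)]
Consider a symmetric nondegenerate collision in the plane, for instance that of two equal Barenblatt solutions. Fix $\gamma=4$ and $\eps=\eps_1(4)$. For a sequence $t_n\to0^+$, we rescale around a point of $E(t_n)$ as in Section \ref{sec:sharp}. We apply Corollary \ref{cor:iter}, and dilate space and time so that $\rho_J=1$. The initial slope tends to infinity and each step divides it by at most $2$, so $J\to\infty$.

We number the pairs $(\rho_j,N_j)$ backward and call them $(R_i,M_i)$. Then $R_0=1$, $N_*/2\le M_0<N_*$, and
\begin{equation}\label{eq:RM}
R_{i+1}=R_i\,e^{M_{i+1}^2},\qquad M_i+e^{-4M_{i+1}/(m-1)}\le M_{i+1}\le2M_i .
\end{equation}
Along a subsequence, each $R_i$ and each $M_i$ converges. The limits satisfy \eqref{eq:RM}, which forces $M_i\to\infty$ as $i\to\infty$.

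The conditions $H^s(R_i,M_i)$ bound $p$ and $\na w$ on bounded subsets of $\{t\le0\}$. By the H\"older estimates and \eqref{eq:w}, the functions $u$, $w$ and $\na w$ converge locally uniformly along a further subsequence. The inequalities in $H^s(R_i,M_i)$ pass to the limit, and the positive $x$-axis is wet at time $0$ by Lemma \ref{lem:growth}(ii).

In the original variables, $\rho_J=o(\sqrt{t_n})$. We may therefore use \eqref{eq:tang} with $\eta$ arbitrarily small, together with \eqref{eq:apriori} and the monotonicity of $(1+t)p$. The limit thus satisfies
$$w_x=v=\pa_tw,\qquad D^2w\ge0,\qquad\pa_tp\ge0 .$$
It is a traveling wave $w=W(x+t,y)$, $p=P(x+t,y)$, and it extends to all times. Where $v=0$ we have $\na w=0$, hence $w=0$ by convexity, so \eqref{eq:w} holds. The dry set is convex and symmetric, and it meets the $x$-axis in $\{x\le0\}$. Its boundary is smooth by Lemma \ref{lem:lip}(iv) with $e=e_1$. This proves (i); the finiteness of $g$ is shown below.
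\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:TW} (Asymptotic behavior)]
The wave satisfies (a) with $\eps=0$. By the last assertion of Proposition \ref{prop:step}, for {\it every} $\eps>0$ it satisfies $H^s(R_i,M_i)$ when $i$ is large. With $\beta_i=M_i/(m-1)$, we claim that
\begin{equation}\label{eq:law}
\log\log R_i\sim\pi\beta_i\qquad\mbox{as }i\to\infty .
\end{equation}

Let $\gamma<\pi$. Proposition \ref{prop:persist}(i) gives
$$0<P(1,0)\le\frac2{M_i}\Big(1+R_i\exp(-e^{\gamma\beta_i})\Big).$$
Since $M_i\to\infty$, we must have $\log R_i\ge e^{\gamma\beta_i}$ for large $i$.

Let now $\gamma>\pi$, and let $\eps$ and $N_*$ be given by Proposition \ref{prop:step}. By Proposition \ref{prop:persist}(ii), the ratio $w_y/v$ is unbounded along the wet half-line $\{x=y>0\}$. We fix a point $z_*$ of this half-line where it exceeds $N_*$. If we apply Corollary \ref{cor:iter} starting from $(R_i,M_i)$, the final radius must satisfy $\rho_J\le|z_*|$. Hence $\log R_i\le\log|z_*|+M_i^3e^{\gamma\beta_i}$. This proves \eqref{eq:law}.

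Finally, let $R_{i-1}/16\le s\le R_i/16$. Then $\log s=\log R_i-O(M_i^2)$, so $\log\log s\sim\pi\beta_i$. The inequality $|w_y|\le M_iw_x$ and \eqref{eq:thin} give
$$\frac s{M_i}\le g(s)\le(1+6\eps)\frac s{M_i}+3R_i\exp(-e^{\beta_i}).$$
The last term is $o(s/M_i)$ and $\eps$ is arbitrary, so (ii) follows. In the same way, Proposition \ref{prop:persist}(i) gives $P(z)\le C|z|/M_i$ for $|z|=s$, which is (iii).
\end{proof}

\end{document}
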